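# Factoring multivariate polynomials modulo $p^4$ is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Modulo a prime, polynomials in any number of variables can be factored efficiently. Modulo $p^4$, Dwivedi, Mittal and Saxena gave an efficient algorithm for one variable. We show that in several variables there is no algorithm at all. For every prime $p$ and every $k\ge4$, deciding whether a polynomial is reducible modulo $p^k$ is equivalent to the halting problem. Three variables suffice for odd $p$, and four for $p=2$. When $k$ is large in terms of $p$, two variables suffice.

The exponent $4$ is optimal: we give a decision procedure for $k\le3$ in any number of variables, and for $k=4$ in two variables. Consequently, multivariate reducibility modulo an integer $m$ is decidable exactly when $m$ is fourth-power-free.

**Keywords:** factor, prime-power, local ring, Hensel lift, undecidable, Hilbert's tenth problem.

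## 1 Introduction

The theory of polynomial factoring rests on two lifting principles. One passes from a prime $p$ to its powers, and the other from one variable to many. The first breaks down when $f\bmod p$ has repeated factors, and much work has gone into repairing it for univariate $f$. We ask whether the two principles can be combined.

Call $f$ *reducible modulo $m$* if it is a product of two non-units of $(\mathbb Z/\langle m\rangle)[x_1,\dots,x_n]$.

**Problem $\mathrm{RED}(m,n)$:** Given $f\in\mathbb Z[x_1,\dots,x_n]$, decide whether $f$ is reducible modulo $m$.

Since the coefficient ring is finite, one might expect exhaustive search to work. However, the degree of $f$ does not bound the degrees of its factors.

**Example.** For every $u\in\mathbb Z[t]$ we have $s^2\equiv(s+pu)(s-pu)\bmod p^2$.

**Example.** The polynomial $s^2-p^2c(t)$ is reducible modulo $p^3$ iff $u^2=c$ has a solution in $\mathbb F_p[t]$.

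So a factor carries unknown polynomials of unbounded degree, and divisibility imposes equations on them.

*We show that from $p^4$ onwards these equations can simulate any computation, and that below $p^4$ their solvability is decidable.*

### 1.1 Previously known results

Over finite fields, multivariate factoring has efficient algorithms [Len85]. Kaltofen [Kal89] showed that, in characteristic zero, small circuits of low degree have small factors; see the survey [BDS25]. Modulo composite numbers, Shamir [Sha93] related multivariate factoring to integer factoring.

Modulo prime powers, work has concentrated on one variable. Von zur Gathen and Hartlieb [GH98] treated exponents $k$ exceeding the valuation of the discriminant. Sălăgean [Sal05] treated $k=2$. Berthomieu, Lecerf and Quintin [BLQ13] found all roots for any $k$.

The work closest to ours is that of Dwivedi, Mittal and Saxena [DMS21]. For $k\le4$ they factor $f$, and describe all lifts of a given factor of $f\bmod p$, in randomized polynomial time. Chakrabarti, Dwivedi and Saxena [CDS24] later found constant-degree factors for any constant $k$. We take from these two papers the view of a factor as a solution to equations over a local ring.

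Undecidable factoring problems are known over specially constructed infinite fields [FS56], where the undecidability is built into the coefficients. We know of no earlier example over a finite commutative ring. Our source of hardness is Hilbert's tenth problem over $\mathbb F_p[t]$, proved undecidable by Denef [Den79].

### 1.2 Our results

Reducibility is recursively enumerable, since one can search for the factors. We call a problem *r.e.-complete* if it is many-one equivalent to the halting problem.

**Theorem 1.** *For every prime $p$ there is a $k_0(p)$ such that $\mathrm{RED}(p^k,2)$ is r.e.-complete for each $k\ge k_0(p)$.*

With one or two more variables, the exponent drops to $4$.

**Theorem 2.** *Let $p$ be a prime and $k\ge4$. Then $\mathrm{RED}(p^k,n)$ is r.e.-complete for each $n\ge3$ if $p$ is odd, and for each $n\ge4$ if $p=2$.*

The next theorem shows that this exponent is optimal. For odd $p$ and $k=4$, so is the number of variables.

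**Theorem 3.** *$\mathrm{RED}(p^k,n)$ is decidable if $k\le3$, and also if $k=4$ and $n\le2$.*

**Corollary 4.** *Let $m\ge2$ and $n\ge4$. Then $\mathrm{RED}(m,n)$ is decidable iff $m$ is not divisible by the fourth power of a prime. For odd $m$ this holds for all $n\ge3$.*

**Remarks. 1)** Our reductions output $f$ together with a proper factor of $f\bmod p$, and $f$ is reducible iff that factor lifts. So the lifting question, which [DMS21] solves efficiently in one variable, is undecidable in three variables modulo $3^4$.

**2)** Divisibility by a given polynomial is decidable. Hence, in the range of Theorems 1 and 2, no computable function of $\deg f$ bounds the least degree of a nontrivial factor of a reducible $f$. A circuit of size $S$ has degree at most $2^S$, so the same is true of circuit size. Thus Kaltofen's theorem has no analogue over $\mathbb Z/\langle p^4\rangle$, even with an arbitrary computable loss.

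### 1.3 Proof overview

**Proof idea of Theorem 1:** We pack a Diophantine system over $\mathbb F_p[t]$ into one equation $\ell(E(\omega))=0$. Here $\omega$ ranges over $\mathbb F_q[t]$, and $\ell$ reads off one coordinate. We then build a polynomial $c(s,t)$ whose candidate divisors of small $s$-degree are parametrized by $\omega$. The precision is chosen so that a single digit of the remainder survives, namely $\ell(E(\omega))$. Finally, we perturb $c$ so that every factorization involves one of these divisors.

**Proof idea of Theorem 2:** The first construction also works with a variable $x$ in place of $p$. This gives an undecidable divisibility problem over $\mathbb F_p[x]/\langle x^N\rangle$, in which the large precision no longer costs powers of $p$. We embed that problem in the $p^3$-digit of a product $(\Phi+pw+p^2\alpha)(\Phi-pw+p^2\beta)$. Two extra factors absorb the errors we wish to ignore, and a perturbation of high degree rules out every other factorization pattern.

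**Proof idea of Theorem 3:** For $k\le4$, apart from a trivial case, one of the two factors is Eisenstein or a unit along each component of $f\bmod p$. Eisenstein divisors are described by finitely many ideals. The remaining nonlinear condition lives where components meet. It is absent for $k\le3$, and it is a finite problem for $n=2$.

## 2 Preliminaries

A bar denotes reduction modulo $p$. We say that $g$ *divides $f$ modulo $p^k$* if $f\in\langle g,p^k\rangle$. A polynomial $g$ is a unit modulo $p^k$ iff $\bar g$ is a nonzero constant.

**Local rings.** If $\bar\varphi$ is irreducible, let $\mathcal O_\varphi$ be the localization of $\mathbb Z[\mathbf x]$ at the prime ideal $\langle p,\varphi\rangle$. It is a regular local ring with parameters $p,\varphi$.

**Lemma 5 (Divisibility).** *Let $f,g,W\in\mathbb Z[\mathbf x]$ with $\bar g\ne0$, and let $k\ge1$.*

1. *$pf\in\langle g,p^{k+1}\rangle$ iff $f\in\langle g,p^k\rangle$.*
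2. *If $\bar g\mid\bar W$, then $p^{k-1}W$ and $W^k$ lie in $\langle g,p^k\rangle$.*
3. *$f\in\langle g,p^k\rangle$ iff this holds in $\mathcal O_\varphi$ for every irreducible $\bar\varphi\mid\bar g$. In particular, a factor of $f$ that is coprime to $g$ modulo $p$ may be cancelled.*

*Parts 1 and 2 also hold in any localization in which $p$ is not a unit.*

*Proof.* If $pf=gh+p^{k+1}r$, then $p\mid h$ because $p$ is prime. This gives (1). For (2), write $W=gh+pr$ and expand. For (3), the local conditions give $\bar g\mid\bar f$, so $f=gh+pf'$. By (1), $f'$ satisfies the local conditions modulo $p^{k-1}$, and we induct on $k$. ∎

**Initial forms.** Fix a variable $x$ and an integer $a\ge1$. Give weight $1$ to $x$, weight $a$ to $p$, and weight $0$ to the other variables. Thus a term $\kappa p^jx^i\cdots$ with $p\nmid\kappa$ has weight $i+aj$.

Let $\nu_x(g)$ be the least weight of a term of $g$. The *initial form* $\mathrm{in}_x(g)\in\mathbb F_p[P,\mathbf x]$ is the sum of the terms of that weight, with $\kappa p^j$ replaced by $\bar\kappa P^j$. As in the classical Newton polygon method, $\nu_x$ is a valuation and $\mathrm{in}_x$ is multiplicative, so both extend to fractions. If $\mathrm{in}_x(g)|_{P=0}$ is nonzero, then it is the part of $\bar g$ of lowest degree in $x$.

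**Diophantine sets.** We use the following strengthening of Denef's theorem.

**Theorem 6 ([Dem07]).** *Let $\mathcal H\subseteq\mathbb F_p[t]$ be recursively enumerable. There is a finite system of polynomial equations over $\mathbb F_p[t]$, with one parameter, that is solvable in $\mathbb F_p[t]$ exactly when the parameter lies in $\mathcal H$.*

Fix $p$, and fix such a system for $\mathcal H=\{t^j:\text{the }j\text{-th Turing machine halts}\}$. An *instance* is this system with a value given to the parameter. Solvability of instances is r.e.-complete.

## 3 Main Results: Proof of Theorems 1, 2 and 3

### 3.1 Diophantine systems to divisors

For a field $\mathbb F_q=\mathbb F_p(\theta)$ of degree $d$, write $\omega\in\mathbb F_q[t]$ as $\sum_{r<d}\omega_r\theta^r$ with $\omega_r\in\mathbb F_p[t]$. Put $\ell(\omega):=\omega_{d-1}$. The next lemma combines Kronecker substitution with the standard Frobenius packing of several equations into one.

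**Lemma 7 (One equation).** *There are a field $\mathbb F_q=\mathbb F_p(\theta)$ of degree $d\ge2$ and an integer $e>d$ with the following property. From an instance one can compute a monic $E\in\mathbb F_q[t][Z]$ of degree $e$, such that the instance is solvable iff $\ell(E(\omega))=0$ for some $\omega\in\mathbb F_q[t]$.*

*Proof.* By naming intermediate results, make every equation either linear or of the form $u_3=u_1u_2$. Add an unknown $u_0$ and the equation $u_0=1$. Replace each product equation by
$$u_4=u_0u_1^p,\qquad u_4u_2^p=u_0u_3^p,$$
where $u_4$ is a new unknown. Every equation is now affine-linear over $\mathbb F_p[t]$ in the quantities $u_i$ and $u_iu_j^p$. The number $m$ of unknowns and the number of equations do not depend on the instance.

Let $\kappa_i:=(p+2)^i$ for $0\le i<m$. Put $d:=(p+2)^m+1$ and $q:=p^d$. Looking at digits in base $p+2$, we see that the numbers $\kappa_i+p\kappa_j$ are distinct and smaller than $d$.

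Impose the equations $\omega_r=0$ for $r\notin\{\kappa_i\}$, and read $\omega_{\kappa_i}$ as $u_i$. Then
$$\omega^{p+1}=\sum_{i,j}u_iu_j^p\,\theta^{\kappa_i+p\kappa_j},$$
so each $u_iu_j^p$ is a coordinate of $\omega^{p+1}$. Every $\mathbb F_p[t]$-linear map $\mathbb F_q[t]\to\mathbb F_p[t]$ has the form $z\mapsto\ell(\gamma z)$. Hence the whole system, including the imposed equations, reads
$$\ell(E_j(\omega))=0\quad(1\le j\le J),\qquad E_j\in\mathbb F_q[t][Z],\quad\deg E_j\le p+1.$$

Let $E_0:=Z^q$. The equation $\ell(E_0(\omega))=0$ says $\omega_{d-1}=0$, which we have already imposed. Choose a power $Q>J$ of $q$, and set $E:=\sum_{j=0}^Jt^jE_j^Q$. This is monic of degree $e:=qQ$. Since $\theta^Q=\theta$,
$$\ell(E(\omega))=\sum_{j=0}^J t^j\,\ell(E_j(\omega))^Q .$$
The $j$-th summand involves only powers of $t$ whose exponent is $j$ modulo $Q$. So the sum vanishes iff every summand does. ∎

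In the next theorem $(O,\pi)$ is either $(\mathbb Z,p)$ or $(\mathbb F_p[x],x)$. Put
$$N:=(d+1)e-d+3 .$$

**Theorem 8 (Reduction theorem).** *From an instance one can compute $c\in\pi O[s,t]$ such that the following are equivalent.*

1. *The instance is solvable.*
2. *$c\in\langle g,\pi^N\rangle$ for some $g\equiv s^d\bmod\pi$.*
3. *$c\in\langle g,\pi^N\rangle$ for some $g\equiv s^a\bmod\pi$ with $1\le a\le d$.*

*Proof.* Let $\mu\in O[V]$ be a monic lift of the minimal polynomial of $\theta$. Lift the coefficient of $Z^j$ in $E$ to $\gamma_j\in O[t][V]$, of degree less than $d$ in $V$, with $V$ standing for $\theta$. Take $\gamma_e=1$. Define
$$\Psi(V):=\sum_{j=0}^e\gamma_j(V)\Big(\frac{\mu(V)}{\pi}\Big)^j,\qquad c:=\pi^{N+d-2}\,\Psi(s/\pi).$$
The denominators in $\Psi(s/\pi)$ divide $\pi^{(d+1)e}$, and $N+d-2=(d+1)e+1$. So $c\in\pi O[s,t]$.

For $\omega\in O[t][V]$ of degree less than $d$ in $V$, put
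$$g_\omega(s):=\pi^d\,(\mu-\pi\omega)(s/\pi).$$
This is monic in $s$ and congruent to $s^d$ modulo $\pi$.

Modulo $\mu-\pi\omega$ we have $\Psi\equiv\sum_j\gamma_j\omega^j$. Let $\sum_{i<d}r_iV^i$, with $r_i\in O[t]$, be the remainder of this last sum on division by $\mu-\pi\omega$. Then $r_{d-1}\equiv\ell(E(\omega(\theta)))\bmod\pi$. The remainder of $c$ on division by $g_\omega$ is
$$\sum_{i<d}\pi^{N+d-2-i}\,r_is^i\ \equiv\ \pi^{N-1}r_{d-1}s^{d-1}\pmod{\pi^N}.$$
Therefore
$$c\in\langle g_\omega,\pi^N\rangle\iff\ell(E(\omega(\theta)))=0\text{ in }\mathbb F_p[t].\tag{1}$$
With Lemma 7, this shows that condition 1 implies condition 2. Clearly condition 2 implies condition 3.

Assume condition 3. Hensel's lemma, applied to the factorization $s^a\cdot1$, lets us take $g$ monic of degree $a$ in $s$. We show that $g$ is some $g_\omega$.

Extend the $\pi$-adic Gauss valuation $v$ of $O[t]$, normalized by $v(\pi)=1$, to an algebraic closure of the fraction field. Let $\pi V_0$ be any root of $g$, and put $z:=\mu(V_0)/\pi$. The root is integral, so $v(c(\pi V_0))\ge N$. This says
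$$v\Big(\sum_j\gamma_j(V_0)z^j\Big)\ge-(d-2).\tag{2}$$

Suppose $v(z)\le-1$. If $v(V_0)\ge0$, then $v(\gamma_j(V_0))\ge0>v(z)$. If $v(V_0)<0$, then
$$v(\gamma_j(V_0))\ge(d-1)v(V_0)>d\,v(V_0)-1=v(z).$$
In both cases $z^e$ is the unique term of least valuation in Eqn. (2). Its valuation is at most $-e<-d$, a contradiction.

Hence $v(\mu(V_0))>0$. So $V_0$ is integral and its residue is a root of $\mu\bmod\pi$. This holds for every root of $g$, so $\pi^{-a}g(\pi V)$ has coefficients in $O[t]$. Its reduction shares a root with $\mu\bmod\pi$, which is irreducible over $\mathbb F_p(t)$. As $a\le d$, we get $a=d$ and $\pi^{-d}g(\pi V)\equiv\mu\bmod\pi$. Thus $g=g_\omega$ for some $\omega$, and Eqn. (1) shows that the instance is solvable. ∎

### 3.2 Divisors to reducibility

The polynomial $c$ has many divisors that carry no information. The next lemma removes them.

**Lemma 9 (Selection).** *Let $k\ge2$, and let $t$ be one of the variables. Let $c,W\in\mathbb Z[\mathbf x]$ with $\bar c=0$ and $\bar W\neq0$. Suppose that, on setting $t=0$, the distinct irreducible factors of $\bar W$ become nonconstant and pairwise coprime. Then*
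$$f:=p^{k-1}W+t\,(c+W^k)$$
*is reducible modulo $p^k$ iff $c$ has a divisor $g$ modulo $p^k$ such that $\bar g$ is a nonconstant divisor of $\bar W$.*

*Proof.* We have $\bar f=t\bar W^k$ and $t\nmid\bar W$. If $\bar g\mid\bar W$, then by Lemma 5(2,3), $g$ divides $f$ modulo $p^k$ iff it divides $c$. In that case its cofactor in $f$ reduces to a multiple of $t$, so it is not a unit. This proves one direction.

Conversely, let $f\equiv gh$ with $g,h$ non-units, named so that $t\nmid\bar g$. Then $\bar g$ is a nonconstant divisor of $\bar W^k$. At $t=0$, the polynomial $g$ divides $p^{k-1}W$ modulo $p^k$. So $\bar g|_{t=0}$ divides $\bar W|_{t=0}$ by Lemma 5(1). By the hypothesis on $W$, no irreducible factor occurs more often in $\bar g$ than in $\bar W$. Thus $\bar g\mid\bar W$, and $g$ divides $c$ modulo $p^k$. ∎

### 3.3 A quadratic congruence inside a factorization modulo $p^4$

Let $R$ be a polynomial ring over $\mathbb Z$ whose variables include $x,y,t$. Let $S$ be its localization at the set $1+\langle p,x,y\rangle$. In $S/\langle p\rangle$, the elements $x$ and $y$ remain distinct primes.

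Fix $a,b\ge1$, and put $X:=x^a$, $Y:=y^b$ and $T:=XY$. The rings $R$ and $S$ have the same quotient by $\langle X,Y,p^2\rangle$, and this quotient is free over $\mathbb Z/\langle p^2\rangle$. Define
$$\lambda_1:=1+y,\quad\lambda_2:=1+y+y^2,\quad\rho_1:=1+x,\quad\rho_2:=1+x+x^2,\quad\eta:=\lambda_1\rho_1,$$
$$X_i:=\lambda_iX+p,\qquad Y_i:=\rho_iY+p,\qquad\Phi:=X_1Y_1,\qquad\Omega:=tT^{13},$$
$$A:=\eta\rho_2+tT^{11}X,\qquad B:=\eta\lambda_2+tT^{11}Y,\qquad\Lambda:=A^4B.$$
The elements $\lambda_i,\rho_i,\eta,A,B,\Lambda$ lie in $1+\langle x,y\rangle$, so they are units of $S$. Let $\mathfrak a:=\langle pX,pY,p^2\rangle$, and note that $\Phi\equiv\eta T\bmod\mathfrak a$.

Given $w_0\in\langle xy\rangle$ and $C\in\langle\Lambda\rangle$ in $R$, set
$$G_0:=Y_2(\Phi+pw_0),\qquad H_0:=X_2(\Phi-pw_0),$$
$$f:=(G_0+\Omega)(H_0+\Omega)+p^3X_2Y_2C.\tag{3}$$
Modulo $p$ we have $G_0+\Omega\equiv TYA$ and $H_0+\Omega\equiv TXB$. We will also use
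$$f=f_0+\Omega(G_0+H_0+\Omega),\qquad f_0:=X_2Y_2(\Phi^2-p^2w_0^2+p^3C).$$

The factorizations of $f$ are controlled by
$$\Delta(w,\alpha,\beta):=w^2-w_0^2+pC-\Phi(\alpha+\beta)-pw(\beta-\alpha).$$

**Lemma 10 (Solution to factor).** *Suppose $\Delta(w,\alpha,\beta)\in\mathfrak a$, where $w-w_0$, $\alpha$ and $\beta$ are multiples of $\Lambda$ in $R$. Then $f$ has a divisor $g$ modulo $p^4$ with $g\equiv TYA\bmod p$.*

*Proof.* Put $G:=Y_2(\Phi+pw+p^2\alpha)$ and $H:=X_2(\Phi-pw+p^2\beta)$. Expanding gives
$$GH\equiv f_0-p^2X_2Y_2\Delta\pmod{p^4}.$$

Both $p$ and $\Lambda$ divide $\Delta$, so $\Delta=p\Lambda\Delta'$. Since $\Lambda$ is a unit modulo $\langle X,Y,p\rangle$, we have $\Delta'\in\langle X,Y,p\rangle$. Now $AB\mid\Lambda$, and $T$ divides $X_2Y_2$ modulo $p$. So there are $\delta,\varepsilon\in R$ with
$$X_2Y_2\Lambda\Delta'\equiv\delta\cdot TXB+\varepsilon\cdot TYA\pmod p.$$

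Let $g:=G+\Omega+p^3\delta$ and $h:=H+\Omega+p^3\varepsilon$. Then $gh\equiv f_0+\Omega(G+H+\Omega)\bmod p^4$, and so
$$f-gh\equiv\Omega\,(G_0-G+H_0-H)\pmod{p^4}.$$
The right side is a multiple of $\Omega\Lambda$, hence of $(TYA)^4$. By Lemma 5(2), it lies in $\langle g,p^4\rangle$. ∎

Next we show that no other factorization pattern is possible. In $\nu_x$ the prime $p$ has weight $a$, and in $\nu_y$ it has weight $b$.

**Lemma 11 (Rigidity).** *Let $f\equiv gh\bmod p^4$ with $g,h\in R$ non-units modulo $p^4$. After swapping $g,h$ if necessary and scaling by constants,*
$$\bar g=TYA,\quad\bar h=TXB,\quad\mathrm{in}_x(g)=\mathrm{in}_x(Y_2\Phi),\quad\mathrm{in}_y(h)=\mathrm{in}_y(X_2\Phi).$$

*Proof.* Modulo $p$, each of $A,B$ is linear in $t$ with coprime coefficients, hence irreducible. At $x=0$ they become $\lambda_1$ and $\lambda_1\lambda_2$, so they are not associates. Since $\bar f=T^3AB$, we have, up to a constant,
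$$\bar g=x^{a'}y^{b'}A^iB^j\qquad\text{with } i,j\in\{0,1\}.$$

As $x\mid w_0$, Eqn. (3) gives
$$\mathrm{in}_x(f)=Y^3(\lambda_1X+P)^2(\lambda_2X+P).$$
This has weight $3a$, while multiples of $p^4$ have weight at least $4a$. So $\mathrm{in}_x(g)\,\mathrm{in}_x(h)=\mathrm{in}_x(f)$. By unique factorization, up to a constant,
$$\mathrm{in}_x(g)=y^m(\lambda_1X+P)^{r}(\lambda_2X+P)^{r'}.$$

Set $P=0$ and compare with the part of $\bar g$ of lowest degree in $x$:
$$y^mX^{r+r'}\lambda_1^{r}\lambda_2^{r'}=x^{a'}y^{b'}\lambda_1^{i+j}\lambda_2^{j}.$$
The polynomials $y,\lambda_1,\lambda_2$ are pairwise coprime in every characteristic. Hence $m=b'$, $r=i+j$, $r'=j$ and $a'=a(i+2j)$. Exchanging the roles of $x$ and $y$ gives $b'=b(2i+j)$.

If $(i,j)=(0,0)$ then $g$ is a unit, and if $(i,j)=(1,1)$ then $h$ is a unit. So we may assume $(i,j)=(1,0)$. This gives $\bar g$ and $\bar h$, and also $\mathrm{in}_x(g)=Y^2(\lambda_1X+P)=\mathrm{in}_x(Y_2\Phi)$. The claim for $h$ is symmetric. ∎

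**Lemma 12 (Factor to solution).** *If $f$ is reducible modulo $p^4$, then $\Delta(w,\alpha,\beta)\in\mathfrak aS$ for some $w,\alpha,\beta\in S$.*

*Proof.* Take $g,h$ as in Lemma 11, and work in $S$.

*Removing $\Omega$.* Modulo $p$, the element $f_0$ is a unit times $T^3$. So $T^{12}\in\langle f_0,p^4\rangle$ by Lemma 5(2). Hence $f\equiv f_0(1+T\tau)\bmod p^4$ for some $\tau\in S$.

Multiply $g$ by $\eta\rho_2/A$, and multiply $h$ by $A/(\eta\rho_2(1+T\tau))$. Both multipliers lie in $1+TS$, so the initial forms do not change. Now
$$gh\equiv f_0\bmod p^4,\qquad g\equiv Y_2\Phi\bmod p,\qquad h\equiv X_2\Phi\bmod p.$$

*The first digit.* Write $g=Y_2\Phi+pg_1$ and $h=X_2\Phi+ph_1$. The product modulo $p^2$ gives $X_2g_1+Y_2h_1\equiv0\bmod p$. As $X_2$ and $Y_2$ are coprime modulo $p$, there are $w,\delta,\varepsilon\in S$ with
$$g=Y_2(\Phi+pw)+p^2\delta,\qquad h=X_2(\Phi-pw)+p^2\varepsilon.$$
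Since $\mathrm{in}_x(g)=\mathrm{in}_x(Y_2\Phi)$, we have $\nu_x(g-Y_2\Phi)>a$. This forces $\nu_x(w)>0$, that is, $x\mid\bar w$. The same argument for $h$ gives $y\mid\bar w$.

*The next two digits.* The congruence $gh\equiv f_0\bmod p^4$ now reads
$$X_2(\Phi-pw)\delta+Y_2(\Phi+pw)\varepsilon\equiv X_2Y_2(w^2-w_0^2+pC)\pmod{p^2}.\tag{4}$$
From $\lambda_2X_1-\lambda_1X_2=py^2$ we get $\Phi\equiv py^2Y_1/\lambda_2\bmod X_2$. So Eqn. (4) implies
$$p\,Y_2\,(y^2Y_1/\lambda_2+w)\,\varepsilon\in\langle X_2,p^2\rangle .$$
Cancel $p$ using Lemma 5(1). Modulo $p$, neither $Y_2$ nor $y^2Y_1/\lambda_2+w$ is divisible by $x$, because $x\mid\bar w$. Hence $X\mid\bar\varepsilon$. Symmetrically, $Y\mid\bar\delta$.

Write $\delta=Y_2\alpha+p\delta'$ and $\varepsilon=X_2\beta+p\varepsilon'$. Then Eqn. (4) becomes
$$X_2Y_2\,\Delta(w,\alpha,\beta)\equiv p\,\Phi\,(X_2\delta'+Y_2\varepsilon')\pmod{p^2}.$$
Modulo $p$, the element $\Phi$ is a unit times $X_2Y_2$. Since $X_2Y_2$ is not a zero divisor modulo $p^2$, we may cancel it. This leaves $\Delta\in\mathfrak aS$. ∎

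### 3.4 Encoding an instance in the congruence

Apply Theorem 8 with $(O,\pi)=(\mathbb F_p[x],x)$. We get $c\in\mathbb F_p[x,s,t]$ such that the instance is solvable iff
$$c\in\langle u,x^N\rangle\quad\text{for some }u\in\mathbb F_p[x,s,t]\text{ with }u\equiv s^d\bmod x.\tag{D}$$
We also write $c$ for an integral lift.

**Theorem 13.** *From an instance one can compute $a,b,w_0,C$ such that the polynomial $f$ of Eqn. (3) has the following properties.*

1. *If (D) holds, then $f$ has a divisor $g$ modulo $p^4$ with $g\equiv TYA\bmod p$.*
2. *If $f$ is reducible modulo $p^4$, then (D) holds.*

*Here $R=\mathbb Z[x,y,t]$ if $p$ is odd, and $R=\mathbb Z[x,y,s,t]$ if $p=2$.*

*Proof.* In each case we choose a monomial $\Theta$ and a monomial ideal $\mathfrak b$ with $\langle X,Y\rangle:\Theta=\mathfrak b$. Then, in both $R$ and $S$,
$$p\Theta z\in\langle X,Y,p^2\rangle\iff z\in\langle p,\mathfrak b\rangle\iff p\Theta z\in\mathfrak a.\tag{5}$$
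Also, $\eta\Lambda$ is invertible modulo $\mathfrak b$. So every residue class modulo $\mathfrak b$ contains a multiple of $\eta\Lambda$.

**Odd $p$.** Rename $s$ as $y$, and let $M:=dN$. Choose
$$X=x^{2N-1},\quad Y=y^{2M},\quad\Theta=x^{N-1}y^M,\quad\mathfrak b=\langle x^N,y^M\rangle,\quad w_0=\Theta y^d,\quad C=\Lambda\Theta c.$$
Note that $T=x\Theta^2$.

Assume (D). Then $c\equiv uv\bmod\langle p,\mathfrak b\rangle$ with $u=y^d+x\xi$, and we may take $\xi$ to be a multiple of $\eta\Lambda$. Put $w:=\Theta u$. Then $\Lambda\mid w-w_0$, and
$$w^2-w_0^2=T\xi(2y^d+x\xi)=\eta T\sigma\qquad\text{with }\Lambda\mid\sigma.$$
Since $p$ is odd, there are multiples $\alpha,\beta$ of $\Lambda$ with $\alpha+\beta=\sigma$ and $\beta-\alpha\equiv\Lambda v\bmod p$. Modulo $p^2$,
$$\Delta\equiv\sigma(\eta T-\Phi)+p\Theta\Lambda(c-uv).$$
Both terms lie in $\mathfrak a$, so Lemma 10 applies.

Conversely, take $w,\alpha,\beta$ from Lemma 12. Reducing $\Delta$ modulo $p$ gives $\bar w^2\equiv\Theta^2y^{2d}\bmod x\Theta^2$. So $\bar w=\Theta\bar u$ with $\bar u\equiv\pm y^d\bmod x$. Replacing $(w,\alpha,\beta)$ by $(-w,\beta,\alpha)$ preserves $\Delta$, so we may take the plus sign.

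Thus $w=\Theta u+pw_1$ with $u=y^d+x\xi$ and $\xi,w_1\in S$. Modulo $\langle X,Y,p^2\rangle$ both $T$ and $\Phi$ vanish, and
$$0\equiv\Delta\equiv p\Theta\big(\Lambda c+u(2w_1+\alpha-\beta)\big).$$
By Eqn. (5), $c\in\langle p,u,x^N,y^M\rangle$. After replacing $\xi$ by a polynomial congruent to it modulo $\langle p,\mathfrak b\rangle$, this membership holds in $R$. Finally, $y^M=(u-x\xi)^N\in\langle u,x^N\rangle$. So (D) holds.

**The prime $2$.** Here $\alpha+\beta$ determines $\beta-\alpha$ modulo $2$, and the congruence becomes a cube root problem. Let $L:=2N-1$ and
$$\gamma:=x^{3L}s^{3d}+y\,x^{2L}c^2,\qquad\mathfrak b:=\langle x^{3L+1},y^2\rangle.$$

*Claim: (D) holds iff $\gamma$ is a cube modulo $\langle2,\mathfrak b\rangle$.*

For $\zeta_0,\zeta_1\in\mathbb F_2[x,s,t]$ we have $(\zeta_0+y\zeta_1)^3\equiv\zeta_0^3+y\zeta_0^2\zeta_1$. The part without $y$ matches that of $\gamma$ iff $\zeta_0=x^Lu$ with $u\equiv s^d\bmod x$. The coefficient of $y$ can then be matched iff $c^2\in\langle u^2,x^{2N}\rangle$.

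This last condition is equivalent to $c\in\langle u,x^N\rangle$. One direction follows by squaring. For the other, keep only the monomials with all exponents even in the two cofactors, and take square roots. This proves the claim.

Now choose
$$X=x^{6L+2},\quad Y=y^4,\quad\Theta=x^{3L+1}y^2,\quad w_0=0,\quad C=\Lambda\Theta\gamma,$$
so that $T=\Theta^2$. Modulo $\langle2,\mathfrak b\rangle$, the unit $\eta\Lambda$ has order a power of $2$, and is therefore a cube.

Assume (D). Then $\eta\Lambda\gamma\equiv\zeta^3\bmod\langle2,\mathfrak b\rangle$ for some multiple $\zeta$ of $\eta\Lambda$. Take $w=\Theta\zeta$, $\alpha=0$ and $\beta=\zeta^2/\eta$. Then
$$\Delta=\beta(\eta T-\Phi)+2\Theta(\Lambda\gamma-\zeta^3/\eta)\in\mathfrak a,$$
and Lemma 10 applies.

Conversely, take $w,\alpha,\beta$ from Lemma 12. Modulo $2$ we get $w^2\equiv\eta\Theta^2(\alpha+\beta)$. So $w=\Theta\zeta+2w_1$ with $\zeta^2\equiv\eta(\beta-\alpha)\bmod2$, and $w^2\equiv T\zeta^2\bmod4$. Modulo $\langle X,Y,4\rangle$,
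$$0\equiv\Delta\equiv2\Theta(\Lambda\gamma-\zeta^3/\eta).$$
By Eqn. (5), $\gamma$ is a cube modulo $\langle2,\mathfrak b\rangle$. So (D) holds. ∎

### 3.5 Algorithm for small exponents

We use standard effective algebra: membership (with cofactors), intersections, quotients and primary components of ideals of $\mathbb Z[\mathbf x]$ [GTZ88], and root finding over finitely generated extensions of $\mathbb F_p$ [DT81]. These also let us compute in $\mathcal O_\varphi$.

Let $\mathrm{ord}_\varphi(g)$ be the multiplicity of $\bar\varphi$ in $\bar g$. Let $\mathrm{ht}_\varphi(g)$ be the valuation of $g$ in the discrete valuation ring $\mathcal O_\varphi/\langle\varphi\rangle$, whose uniformizer is $p$. One of these two numbers is positive iff the other is.

The next lemma adapts the digit-by-digit root finder of [BLQ13], which is also used in [DMS21].

**Lemma 14 (Local divisors).** *Suppose $\bar f\neq0$, $\mathrm{ht}_\varphi(f)<k$ and $0\le a\le\mathrm{ord}_\varphi(f)$. One can compute a finite list of ideals of $\mathbb Z[\mathbf x]$ such that, for every $g$ with $\mathrm{ord}_\varphi(g)=a$:*

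1. *If $g$ lies in a listed ideal, then $f\in\langle g,p^k\rangle\mathcal O_\varphi$.*
2. *The converse holds if $\mathrm{ht}_\varphi(g)\le1$ or $a=\mathrm{ord}_\varphi(f)$.*

*Proof.* We list ideals of $\mathcal O:=\mathcal O_\varphi$ and contract them to $\mathbb Z[\mathbf x]$. For $a=0$, take $\langle1\rangle$. For $a=\mathrm{ord}_\varphi(f)$, take $\langle f,p^k\rangle$; here a quotient of $f$ by $g$, or of $g$ by $f$, must be a unit.

In the remaining case, call $g$ *Eisenstein* if $\mathrm{ord}_\varphi(g)=a$ and $\mathrm{ht}_\varphi(g)=1$. Such a $g$ is an associate of $p-\varphi^az$ for a unit $z$. So $\mathcal O/\langle g\rangle$ is a discrete valuation ring with uniformizer $\varphi$, and its valuation satisfies $v_g(p)=a$. Thus $f\in\langle g,p^k\rangle$ iff $v_g(f)\ge ka$.

We build a tree whose nodes are pairs $(\gamma,m)$, where $\gamma$ and $\varphi$ generate the maximal ideal. A node stands for the Eisenstein elements that are associates of $\gamma-\varphi^mz$ for some $z\in\mathcal O$. The root is $(p,a)$.

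At a node, give $\varphi$ weight $1$ and $\gamma$ weight $m$. Let $r$ be the largest integer such that $f$ lies in the ideal generated by the products $\varphi^i\gamma^j$ of weight at least $r$. Write
$$f=\sum_{0\le j\le r/m}f_j\,\varphi^{r-mj}\gamma^j+(\text{terms of larger weight}).$$
Let $F(Z)$ be the reduction of $\sum_jf_jZ^j$ to the residue field of $\mathcal O$. It is nonzero by the maximality of $r$. For $g=\gamma-\varphi^mz$ we have $v_g(f)\ge r$, with strict inequality iff the residue of $z$ is a root of $F$.

If $r\ge ka$, list the ideal $\langle\gamma,\varphi^m\rangle$. Otherwise, for each root of $F$, choose a lift $z_0$ and create the child $(\gamma-\varphi^mz_0,\,m+1)$. At the root of the tree, use only the nonzero roots of $F$.

Suppose $z$ and $z_0$ have the same residue. Then $z-z_0\in\langle\gamma-\varphi^mz_0,\varphi\rangle$, so $\gamma-\varphi^mz$ belongs to that child. Hence no Eisenstein divisor is lost. The tree is finite, because $F$ is a nonzero constant when $r<ka\le m$. This proves part 2.

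At the root, $r\le a\cdot\mathrm{ht}_\varphi(f)<ka$. So every listed ideal has $m>a$ and $\gamma$ Eisenstein. An element $g$ of such an ideal with $\mathrm{ord}_\varphi(g)=a$ must have a unit as its coefficient of $\gamma$. It therefore belongs to the node, and $v_g(f)\ge ka$. This proves part 1. ∎

**Algorithm 1.** *Input:* $f$ with $\bar f$ nonconstant, where either $k\le3$, or $k=4$ and $n\le2$.

1. Factor $\bar f$, and fix a lift $\varphi$ of each distinct irreducible factor.
2. If some $\varphi$ divides $f$ modulo $p^k$, stop, and answer "reducible" iff $\bar f$ is reducible.
3. Otherwise, run over all of the following choices:
   - a factorization $\bar f=\tilde g\tilde h$ into nonconstant polynomials;
   - a partition of the $\varphi$'s into sets $I$ and $J$, with $J$ empty if $k\le3$;
   - for each $\varphi$, an ideal from Lemma 14, taking $a=\mathrm{ord}_\varphi(\tilde g)$ if $\varphi\in I$ and $a=\mathrm{ord}_\varphi(\tilde h)$ if $\varphi\in J$.
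4. For each choice, let $\mathcal G$ be the set of lifts of $\tilde g$ that lie in all the ideals chosen for $I$. Define $\mathcal G'$ likewise from $\tilde h$ and $J$. Put $\chi:=\prod_I\varphi$, $\psi:=\prod_J\varphi$ and $r:=k\deg\bar f$. Answer "reducible" if there are $G\in\mathcal G$ and $H\in\mathcal G'$ with
$$f\equiv GH\bmod\langle\chi^{2r},\psi^{2r},p^k\rangle.\tag{6}$$
5. If no choice succeeds, answer "not reducible".

**Theorem 15.** *Algorithm 1 is effective and correct.*

*Proof.* Each of $\mathcal G,\mathcal G'$ is either empty or a coset of an ideal, and can be computed. The quotient ring in Eqn. (6) is zero if $J$ is empty. It is finite if $n\le2$, because $\bar\chi$ and $\bar\psi$ are coprime. So Step 4 is a finite search.

Step 2 is correct, since the cofactor of $\varphi$ is a unit iff $\bar f$ is irreducible. If Step 2 does not stop, then $\mathrm{ht}_\varphi(f)<k$ for every $\varphi$, by Lemma 5(3).

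Suppose $f\equiv gh\bmod p^k$ with $g,h$ non-units. Then for every $\varphi$,
$$\mathrm{ht}_\varphi(g)+\mathrm{ht}_\varphi(h)=\mathrm{ht}_\varphi(f)\le k-1 .$$
If $k\le3$, then either $\mathrm{ht}_\varphi(g)\le1$ or $\mathrm{ht}_\varphi(h)=0$. In the latter case $\mathrm{ord}_\varphi(g)=\mathrm{ord}_\varphi(f)$. If $k=4$, then one of the two heights is at most $1$, and we put $\varphi$ in $I$ or $J$ accordingly. By Lemma 14(2), some choice succeeds with $(G,H)=(g,h)$.

Conversely, suppose Eqn. (6) holds. Then
$$f\equiv GH+\chi^{2r}\alpha+\psi^{2r}\beta\pmod{p^k}.$$
Modulo $p$ the last two terms cancel, and $\bar\chi,\bar\psi$ are coprime. So after changing $(\alpha,\beta)$ by a multiple of $(\psi^{2r},-\chi^{2r})$, both $\alpha$ and $\beta$ are divisible by $p$.

All divisibilities below are modulo $p^k$. If $\varphi\in I$, then in $\mathcal O_\varphi$ the element $G$ divides $f$ by Lemma 14(1), and divides $\chi^r$ by Lemma 5(2). As $\psi$ is a unit there, $G$ divides $\beta$. If $\varphi\in J$, then $G$ divides $\psi^r$ in $\mathcal O_\varphi$.

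By Lemma 5(3), $\psi^r\beta\equiv G\beta'$ for some polynomial $\beta'$, and necessarily $p\mid\beta'$. Symmetrically, $\chi^r\alpha\equiv H\alpha'$ with $p\mid\alpha'$. Hence
$$f\equiv(G+\chi^r\alpha')(H+\psi^r\beta')-(\chi\psi)^r\alpha'\beta'\pmod{p^k}.$$
The polynomial $g:=G+\chi^r\alpha'$ lifts $\tilde g$, so it divides $(\chi\psi)^r$ by Lemma 5(2). Thus $g$ divides $f$. Its cofactor lifts $\tilde h$, so $f$ is reducible. ∎

### 3.6 Wrapping up Theorems 1, 2 & 3

*Proof of Theorem 1.* Take $k_0(p):=N$, which does not depend on the instance. Compute $c$ from Theorem 8 with $(O,\pi)=(\mathbb Z,p)$. For $k\ge N$, put
$$f:=p^{k-1}s^d+t\,(p^{k-N}c+s^{dk}).$$
By Lemmas 9 and 5(1), $f$ is reducible modulo $p^k$ iff condition 3 of Theorem 8 holds. This happens iff the instance is solvable. ∎

*Proof of Theorem 2.* Let $f$ be given by Theorem 13, and let $W:=TYA$. Since $\bar f=W\cdot TXB$, the following are equivalent:

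- the instance is solvable;
- $f$ has a divisor $g$ modulo $p^4$ such that $\bar g$ is a nonconstant divisor of $\bar W$;
- $f$ is reducible modulo $p^4$.

This settles $k=4$.

For $k>4$, apply Lemma 9 to $W$ and $p^{k-4}f$. At $t=0$ the irreducible factors of $\bar W$ become $x$, $y$ and $\eta\rho_2$, which are nonconstant and pairwise coprime. By Lemma 5(1), the resulting polynomial is reducible modulo $p^k$ iff the second condition above holds.

Finally, extra variables do not affect the reducibility of a polynomial that is nonzero modulo $p$. They cannot occur in the reductions of its factors, so we may set them to zero. ∎

*Proof of Theorem 3.* The case $k=1$ is factoring over $\mathbb F_p$, so let $k\ge2$. If $\bar f$ is a nonzero constant, then $f$ is a unit. If $f=pf'$, then one factor in any factorization is divisible by $p$. So in this case $f$ is reducible iff $f'$ is not a unit. All other inputs are handled by Theorem 15. ∎

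*Proof of Corollary 4.* By Chinese remaindering, the polynomial ring modulo $m$ is a product of polynomial rings modulo prime powers. An element of this product is reducible iff at least two of its components are non-units, or exactly one is a non-unit and that component is reducible. Theorem 3 now gives decidability for fourth-power-free $m$. For any other $m$, use Theorem 2 in one component and put $1$ in the rest. ∎

## 4 Conclusion

Multivariate reducibility modulo $p^k$ is decidable for $k\le3$ and equivalent to the halting problem for $k\ge4$. Any general factoring procedure over these rings must therefore restrict either its inputs or the degrees of the factors it looks for.

Two ranges remain open: two variables with $5\le k<k_0(p)$, and three variables with $p=2$ and $4\le k<k_0(2)$. Our $k_0(p)$ is very large, and it grows with $p$ because of the use of Frobenius powers in Lemma 7. We do not know whether bivariate reducibility is decidable modulo $p^5$.

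Our results concern computability. They do not determine the running time of univariate factoring beyond $p^4$, the question raised in [DMS21].
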